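\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{algtheorem}[theorem]{Algebraic Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fii}{\mathfrak i}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
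\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\gl}{\mathfrak{gl}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}

\title{Isometry algebras of pseudo-Riemannian manifolds\\ of finite volume and arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the Lie algebra of a group acting isometrically, not necessarily transitively, on a pseudo-Riemannian manifold of finite volume and index $q$. Apart from a compact factor, it has an ideal of Heisenberg type whose codimension is bounded in terms of $q$. It also embeds in a Lie algebra with a bi-invariant metric whose index is bounded in terms of $q$, whatever the dimension of the manifold. For $q=1$ the bound is $1$, by the classification of Adams--Stuck and Zeghib. We show that in general it grows at least quadratically.
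\end{abstract}

\section{Introduction}

The \emph{index} of a symmetric bilinear form is its number of negative squares. A \emph{metric Lie algebra} is a finite-dimensional real Lie algebra with a nondegenerate $\ad$-invariant symmetric bilinear form. If the Lie algebra of a connected group $L$ is metric of index $q$ and $\Gamma\subset L$ is a lattice, then $L/\Gamma$ is a pseudo-Riemannian manifold of finite volume and index $q$. Every subgroup of $L$ acts on it by isometries.

In index $1$, all Lie algebras of isometry groups arise in this way. Zeghib \cite{Ze1} and, independently for compact manifolds, Adams and Stuck \cite{AS} proved that such an algebra is the direct sum of a compact semisimple algebra, an abelian algebra and at most one further summand. This summand is $\mathfrak{sl}(2,\R)$, the algebra of the affine group of the line, a Heisenberg algebra or a twisted Heisenberg algebra. Thus it is either of dimension at most $3$ or of Heisenberg type, and in all cases it embeds in a metric Lie algebra of index $1$.

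We determine what becomes of these two properties in arbitrary index.

\subsection{Examples}

\subsubsection{Semisimple and cotangent algebras}
A semisimple algebra is metric for its Killing form. Any Lie algebra $\fb$ is contained in the cotangent algebra $T^*\fb=\fb\ltimes\fb^*$, which is metric of index $\dim\fb$ for the duality pairing. So the existence of a metric envelope says nothing. What matters is its index.

\subsubsection{Twisted Heisenberg algebras}\label{sec:double}
Let $W$ be a Euclidean space and $\fk\subset\fo(W)$ a subalgebra. Define $\mu\colon\Lambda^2W\to\fk^*$ by
\begin{equation}\label{eq:mu}
\mu(w,w')(X)=\langle Xw,w'\rangle .
\end{equation}
The bracket $[w,w']=\mu(w,w')$ makes $W\oplus\fk^*$ a nilpotent algebra, and $\fk\ltimes(W\oplus\fk^*)$ is metric of index $\dim\fk$. This is a double extension in the sense of Medina and Revoy \cite{MR}. The twisted Heisenberg algebras have $\dim\fk=1$. Since $W$ can be arbitrarily large, the index does not bound the dimension.

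\subsection{Structure and embedding}

Throughout, $M$ is a connected smooth pseudo-Riemannian manifold of finite volume and index $q$, and $G$ is a connected Lie group acting isometrically on $M$ with discrete kernel. Its Lie algebra is $\g$. We assume neither compactness, completeness, analyticity nor homogeneity.

\begin{theorem}[Structure]\label{thm:structure}
There is a direct sum of ideals $\g=\fk_0\oplus\g_1$, with $\fk_0$ compact semisimple, and there are ideals $Z\subset\h$ of $\g_1$ with the following properties.
\begin{enumerate}
\item[(i)] $Z$ is central in $\h$ and contains $[\h,\h]$, and $\dim Z\le q(q+1)/2$.
\item[(ii)] The codimension of $\h$ in $\g_1$ is bounded by a polynomial in $q$.
\item[(iii)] The action of $\g$ on $W=\h/Z$ preserves a Euclidean product, and its image $\fk\subset\fo(W)$ has dimension at most $q$. The map $\mu$ of \eqref{eq:mu} factors through the bracket $\Lambda^2W\to Z$.
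\end{enumerate}
\end{theorem}

\begin{theorem}[Embedding]\label{thm:embedding}
For every $q$ there is an integer $f(q)$ such that, for all $M$ and $G$ as above, $\g$ is isomorphic to a subalgebra of a metric Lie algebra of index at most $f(q)$.
\end{theorem}

Let $f(q)$ denote the least such integer. The Lorentzian classification gives $f(1)=1$, which suggests that $f(q)=q$. This is false.

\begin{theorem}\label{thm:example}
Let $q=2r-1$ with $r\ge2$. There is a real-analytic manifold of finite volume and signature $(q,q)$, with a locally faithful isometric action of a group $S^1\ltimes\R^{r(r-1)}$ whose Lie algebra embeds in no metric Lie algebra of index less than $r(r-1)$. In particular $f(q)\ge(q^2-1)/4>q$ for odd $q\ge5$.
\end{theorem}

\begin{remark}
These theorems fall short of an explicit list in each index. Our proof gives no explicit upper bound for $f$. The manifolds of Theorem \ref{thm:example} are not claimed to be compact. Finally, we do not study the arithmetic conditions on the eigenvalues of $\fk$, which in index $1$ say that the weights of a twisted Heisenberg algebra are commensurable \cite{AS,Ze1}.
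\end{remark}

The subject begins with Zimmer \cite{Zi} and Gromov \cite{Gr}. A detailed account of the Lorentzian case in finite volume is in \cite{Gu}. In higher index much less is known; see the survey \cite{Me}. Actions of simple groups have been studied by Quiroga-Barranco and others (see \cite{QB}). Transitive actions have been studied by Baues, Globke and Zeghib \cite{BG,BGZ}, whose work on nil-invariant forms is the closest to ours. For a transitive action, the metric induces a form on $\g$ whose kernel is the stabilizer. In general the orbits can be degenerate, and even totally isotropic, so the missing dual directions have to be constructed.

\subsection{Ingredients of the proof}

The \emph{defect} of a symmetric bilinear form is the largest dimension of a subspace on which it is negative semidefinite. It is the sum of the index and the dimension of the kernel.

Let $\fr$ be the radical of $\g$ and $\n$ its nilradical. Fix a Levi subalgebra and let $\s$ be the sum of its noncompact simple ideals. Since $[\g,\fr]\subset\n$, the subspace
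\[
\fd=\s+\n
\]
is an ideal, and $\g/\fd$ is the sum of a compact semisimple algebra and an abelian one. The ideal $\fd$ is spanned by elements $X$ for which $\ad X$ is nilpotent on $\g$.

\begin{definition}
An invariant symmetric bilinear form $\kappa$ on $\g$ satisfies \emph{condition $(*_N)$} if its restriction to $\fd$ has defect at most $N$.
\end{definition}

We follow the plan of \cite{Ze1}: the geometry produces an invariant form with controlled degeneracy, and the rest is algebra. Our form comes from a single generic point, rather than from integration over $M$.

\begin{proposition}\label{prop:kappa}
The algebra $\g$ carries an invariant form $\kappa$ satisfying $(*_N)$ with $N=q(q+1)/2$. Moreover, if $\fz\subset[\fd,\fd]$ is totally isotropic for $\kappa$, then $\fz^\perp$ has codimension at most $q$ in $\g$.
\end{proposition}

\subsection{An algebraic result}

\begin{algtheorem}\label{thm:alg}
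Let $\g$ be any finite-dimensional real Lie algebra with an invariant form $\kappa$ satisfying $(*_N)$.
\begin{enumerate}
\item[(a)] There is a direct sum of ideals $\g=\fk_0\oplus\g_1$, with $\fk_0$ compact semisimple, and an ideal $\h\subset\n$ whose codimension in $\g_1$ is bounded by a polynomial in $N$, such that $\kappa$ is positive semidefinite on $\h$. The kernel $Z$ of $\kappa|_\h$ is central in $\h$ and contains $[\h,\h]$.
\item[(b)] $\g$ embeds in a metric Lie algebra whose index is bounded in terms of $N$.
\end{enumerate}
\end{algtheorem}

Conversely, on any subalgebra of a metric Lie algebra of index $N$, the restricted form satisfies $(*_N)$. So, up to changing $N$, this condition characterizes the subalgebras of metric Lie algebras of bounded index.

The difficulty in (b) is that the bracket $\Lambda^2W\to Z$ is an essentially arbitrary family of skew forms. Such a family generally generates all of $\fo(W)$, so the construction of \S\ref{sec:double} would give an unbounded index. Moreover, $[\h,\h]$ may also be reached by long brackets in the remaining part of $\g$. We handle the first problem by a dilation, in the spirit of Naimark's theorem in operator theory, and the second by a splitting theorem of Iwasawa and Hochschild.

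\section{The condition $(*_N)$}

We prove Proposition \ref{prop:kappa}. The use of recurrence below goes back to Furstenberg's proof of the Borel density theorem \cite{Fu} and to \cite{Zi}; compare also \cite{BG}.

Write $X(x)$ for the value at $x$ of the Killing field defined by $X\in\g$, and set
\[
b_x(X,Y)=\langle X(x),Y(x)\rangle,\qquad \fd_x=\{X\in\fd: X(x)=0\}.
\]
Both depend equivariantly on $x$.

\begin{lemma}\label{lem:compact}
The image of $G$ in the linear group of the span of the forms $b_x$ is relatively compact. In particular every $b_x$ is $\ad(\fd)$-invariant.
\end{lemma}

\begin{proof}
Otherwise there are $g_n\in G$ whose operator norms on this span tend to infinity, with $g_n/\|g_n\|\to T\ne0$. Then $\|b_{g_nx}\|\to\infty$ on the nonempty open set $\{x:Tb_x\neq0\}$. This is impossible, because the volume is finite and the functions $x\mapsto\|b_{g_nx}\|$ all have the same distribution. The last assertion holds because a bounded unipotent one-parameter group is trivial.
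\end{proof}

\begin{lemma}\label{lem:stab}
There is a point $x$ with $\dim\fd_x\le q(q-1)/2$.
\end{lemma}

\begin{proof}
A recurrent point of a unipotent flow on a projective space, hence on a Grassmannian, is fixed. Apply Poincar\'e recurrence to the map $x\mapsto\fd_x$ and to a basis of $\fd$ consisting of $\ad$-nilpotent elements. It follows that $\fd_x$ is an ideal of $\fd$ for almost every $x$. Choose such an $x$ in the open set where the space $T=\{Y(x):Y\in\fd\}$ has maximal dimension.

Let $X\in\fd_x$. As a Killing field vanishing at $x$, it is determined by the skew endomorphism $A=(\nabla X)_x$. For $Y\in\fd$ we have $AY(x)=\pm[X,Y](x)=0$. So $A$ vanishes on $T$, and its image lies in $T^\perp$.

Let $x(t)$ be a curve with $x(0)=x$. The dimension of the stabilizer is constant near $x$, so there is a smooth family $X_t\in\fd_{x(t)}$ with $X_0=X$. Differentiating $X_t(x(t))=0$ gives $A\dot x(0)=-\dot X_0(x)\in T$.

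The image of $A$ therefore lies in the totally isotropic space $J=T\cap T^\perp$, which has dimension at most $q$. The skew endomorphisms with image in $J$ form a space isomorphic to $\Lambda^2J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kappa}]
Take $x$ as in Lemma \ref{lem:stab} and put $b=b_x$. A negative semidefinite subspace of $T_xM$ has dimension at most $q$. Hence $b|_\fd$ has defect at most $q+q(q-1)/2=N$. By Lemma \ref{lem:compact},
\begin{equation}\label{eq:inv}
b([X,y],y')=b(X,[y,y'])\qquad(X\in\g,\ y,y'\in\fd).
\end{equation}
The right side is skew in $y,y'$, so $b|_\fd$ is invariant under all of $G$.

Let $\kappa$ be the average of $b$ over the compact closure given by Lemma \ref{lem:compact}. It is invariant and agrees with $b$ on $\fd\times\fd$, so it satisfies $(*_N)$. By \eqref{eq:inv} it also agrees with $b$ on $\g\times[\fd,\fd]$. If $\fz\subset[\fd,\fd]$ is totally isotropic, its values at $x$ span a totally isotropic subspace of $T_xM$, of dimension at most $q$. The linear form $\kappa(\cdot,z)$ depends only on $z(x)$, which proves the last assertion.
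\end{proof}

\section{The Heisenberg ideal}

We prove part (a) of Theorem \ref{thm:alg}. In this section and the next, \emph{bounded} means bounded in terms of $N$. All the bounds in this section are polynomial.

\begin{lemma}\label{lem:linear}
Let $E$ carry a symmetric bilinear form of defect at most $N$. Let $\fa$ be a Lie algebra with compact or trivial Levi factor, acting on $E$ by skew endomorphisms. Then there is an invariant subspace $E'$ of codimension at most $N$ on which the form is positive semidefinite. The kernel $J$ of the form on $E'$ contains the kernel of the form on $E$, and $\dim J\le N$.
\end{lemma}

\begin{proof}
Let $J$ be a maximal invariant totally isotropic subspace. It contains the kernel of the form. The nondegenerate space $\bar E=J^\perp/J$ has no nonzero invariant totally isotropic subspace. Every invariant subspace of $\bar E$ is therefore nondegenerate, and $\bar E$ is completely reducible.

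Consequently the image of $\fa$ in $\gl(\bar E)$ is the sum of a compact semisimple algebra and a centre consisting of semisimple endomorphisms. The latter have purely imaginary eigenvalues, since the eigenvalues with positive real part would define an invariant totally isotropic subspace. So the image of $\fa$ generates a relatively compact group, and there is an invariant orthogonal splitting $\bar E=\bar E^+\oplus\bar E^-$ into definite subspaces. Let $E'$ be the preimage of $\bar E^+$. Its codimension is the index of $E$.
\end{proof}

An element of $\fa$ that acts nilpotently is zero on the Euclidean space $E'/J$. In particular, a nilpotent skew endomorphism of $E$ has rank at most $2N$.

\begin{lemma}\label{lem:derived}
The ideal $\fm=[\fd,\fd]$ has bounded dimension.
\end{lemma}

\begin{proof}
The sum $\fu$ of the positive restricted root spaces of $\s$ is totally isotropic for any invariant form, so $\dim\fu\le N$. If $\mathfrak p$ is the noncompact part of a Cartan decomposition of $\s$, then $\dim\mathfrak p=\operatorname{rank}_\R\s+\dim\fu\le2N$. The compact part acts faithfully on $\mathfrak p$, so $\dim\s$ is bounded. Using a basis of $\s$ made of nilpotent elements, we get $\dim[\s,\fd]\le2N\dim\s$.

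Next apply Lemma \ref{lem:linear} to the action of $\n$ on itself. Then $[\n,E']\subset J$ and $\codim E'\le N$, so $\dim[\n,\n]\le N+N^2$.
\end{proof}

Let $\fk_0$ be the sum of the compact simple ideals of the Levi subalgebra that centralize $\n$. Since $[\fk_0,\fr]\subset\n$, complete reducibility shows that $\fk_0$ centralizes $\fr$. It is thus a direct summand of $\g$. It has a positive definite invariant form, so we may discard it in both parts of Theorem \ref{thm:alg}. From now on $\fk_0=0$.

Let $R$ be the kernel of $\kappa|_\fd$. It is an ideal of $\g$ of dimension at most $N$. Invariance of $\kappa$ gives
\begin{equation}\label{eq:R}
[\fm^\perp,\fd]\subset R .
\end{equation}

\begin{lemma}\label{lem:codim}
The nilradical has bounded codimension.
\end{lemma}

\begin{proof}
The ideal $\fii=\{X\in\fm^\perp:[X,R]=0\}$ has codimension at most $\dim\fm+N^2$. By \eqref{eq:R}, $\ad X\circ\ad Y$ vanishes on $\fd$ for all $X,Y\in\fii$. The intersection of $\fii$ with the Levi subalgebra is a Levi subalgebra of $\fii$. It centralizes $\fd$, so it lies in $\fk_0=0$. Hence $\fii\subset\fr$ and $[\fii,\g]\subset\n$. Every element of $\fii$ is then $\ad$-nilpotent, and $\fii\subset\n$.
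\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}(a)]
The ideal $E=\n\cap\fm^\perp$ has bounded codimension in $\g$. By \eqref{eq:R}, the action of $\g$ on $E/(R\cap E)$ factors through $\g/\fd$, so Lemma \ref{lem:linear} applies to it. Taking preimages gives ideals
\[
R\cap E\subset J\subset E'\subset E
\]
such that $E'$ has bounded codimension and $\kappa|_{E'}$ is positive semidefinite with kernel $J$. We have $\dim J\le N$.

Let $\h$ be the centralizer of $J$ in $E'$. It is an ideal of $\g$, of codimension at most $N^2$ in $E'$. The kernel $Z=\h\cap J$ of $\kappa|_\h$ is central in $\h$, and $[\h,\h]\subset R\cap\h\subset Z$.
\end{proof}

\section{The metric envelope}

We now prove part (b). The form $\kappa$ induces a Euclidean product on $W=\h/Z$, which is therefore a semisimple $\g$-module.

\subsection{Two cohomological facts}

\begin{lemma}\label{lem:support}
Let $\fb$ be a Lie algebra, $L$ a $\fb$-module and $W$ a semisimple $\fb$-module, all finite-dimensional. Put $C=\Lambda^j\fb^*\otimes L$. Every class in $H^j(\fb,L\otimes W)$ has a representative with values in $L\otimes W_1$, for some submodule $W_1\subset W$ of dimension at most $(\dim C)^3$.
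\end{lemma}

\begin{proof}
Let $S$ be a simple module with $H^j(\fb,L\otimes S)\ne0$. A Lie algebra acts trivially on its own cohomology, so the trivial module is a composition factor of $C\otimes S$. In characteristic zero, tensor products of semisimple modules are semisimple. Hence $S$ is a composition factor of $C^*$.

The class is thus represented in $C\otimes W'$, where $W'$ is the sum of the isotypic components of $W$ whose type occurs in $C^*$. The unital associative algebra generated by $\fb$ on $W'$ has dimension at most $(\dim C)^2$. The representative involves at most $\dim C$ vectors of $W'$, and we take for $W_1$ the submodule they generate.
\end{proof}

The next statement, without the bound, is due to Iwasawa \cite{Iw} and Hochschild \cite{Ho}. We include a proof.

\begin{lemma}\label{lem:efface}
Let $\alpha$ be a $2$-cocycle of a Lie algebra $\fb$ with values in a module $Z$, both finite-dimensional over $\R$. Then $\alpha$ is a coboundary in some $\fb$-module $E\supset Z$ whose dimension is bounded in terms of $\dim\fb$ and $\dim Z$.
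\end{lemma}

\begin{proof}
We first find a finite-dimensional $E$, over any field of characteristic zero. Let $\fe$ be the extension of $\fb$ by $Z$ defined by $\alpha$. It suffices to find a $\fb$-module $E\supset Z$ and a $1$-cocycle $\fe\to E$ that is the identity on $Z$.

By Ado's theorem, $\fe$ has a faithful representation in which its nilradical acts nilpotently. Let $\mathbf E$ be the smallest algebraic group whose Lie algebra contains $\fe$. Then $\mathbf Z=\exp Z$ is a normal vector subgroup, which we identify with $Z$. The quotient $\mathbf E/\mathbf Z$ is affine, so the $\mathbf Z$-torsor $\mathbf E$ over it is trivial. Thus there is a regular map $s\colon\mathbf E\to Z$ with $s(zg)=z+s(g)$.

Let $\mathbf E$ act on the regular maps $F\colon\mathbf E\to Z$ by $(gF)(h)=\mathrm{Ad}(g)F(g^{-1}h)$. The maps constant on the cosets of $\mathbf Z$ form a locally finite submodule. It contains $Z$, as the constant maps, and $\mathbf Z$ acts trivially on it. It also contains $gs-s$ for every $g$. So $X\mapsto-Xs$ is a $1$-cocycle of $\fe$ in this submodule, equal to the identity on $Z$. Its values generate the required $E$.

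For fixed dimensions of $\fb$ and $Z$, the existence of a suitable $E$ of dimension at most $n$ is a first-order condition on the structure constants of $(\fb,Z,\alpha)$. If no $n$ worked for all real data of these dimensions, an ultraproduct would give data over an ultrapower of $\R$ for which no finite-dimensional $E$ exists. This contradicts the first part.
\end{proof}

\subsection{Separating the bracket of $W$}

Apply Lemma \ref{lem:support} to the class in $H^2(\g/\h,W)$ of the extension $\g/Z$. We get a submodule $W_1$ of bounded dimension and a decomposition $\g/Z=\fc\ltimes W_1^\perp$, where $\fc$ is a subalgebra of bounded dimension containing $W_1$. Replace $\h$ by the preimage of $W_1^\perp$. The conclusions of (a) still hold, and now
\[
\bar\g:=\g/Z=\fc\ltimes W .
\]
Let $\omega\colon\g\to\bar\g\to W$ be the projection. It is a $1$-cocycle:
\[
\omega[a,b]=a\cdot\omega b-b\cdot\omega a .
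\]
Let $\beta\colon\Lambda^2W\to Z$ be the equivariant map given by the bracket of $\h$, and let $\fz=[\h,\h]$ be its image.

Choose a linear section $\bar\g\to\g$. It identifies $\g$ with $Z\oplus\bar\g$, with a bracket given by a $2$-cocycle $\alpha\colon\Lambda^2\bar\g\to Z$ that equals $\beta$ on $\Lambda^2W$. The restriction of $\alpha$ to $\fc\times W$ is a $1$-cocycle of $\fc$ in $\Hom(W,Z)=Z\otimes W^*$. Changing the section on $W$ changes this cocycle by an arbitrary coboundary. By Lemma \ref{lem:support}, we may assume that $\alpha(\fc,W_0)=0$ for a submodule $W_0\subset W$ of bounded codimension. Then
\[
\h_0=\fz\oplus W_0
\]
is an ideal of bounded codimension in $\g$.

The cup product $\beta(\omega\cdot,\omega\cdot)$ is a $2$-cocycle. So is $\alpha'=\alpha-\beta(\omega\cdot,\omega\cdot)$, and $\alpha'$ vanishes when one argument lies in $W_0$. It therefore descends to $\fb=\bar\g/W_0$, which has bounded dimension. By Lemma \ref{lem:efface}, there are a $\fb$-module $E\supset Z$ of bounded dimension and a linear map $\psi\colon\fb\to E$ such that
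\[
\alpha'(X,Y)=X\psi(Y)-Y\psi(X)-\psi[X,Y].
\]
Regard $E$ as a $\g$-module, and define $\theta\colon\g\to E$ by $\theta(z,X)=z+\psi(X)$. Then
\[
\theta[a,b]=a\theta(b)-b\theta(a)+\beta(\omega a,\omega b).
\]

Put $V=E/\fz$ and choose a linear splitting $E=\fz\oplus V$. The action has the form
\[
a(z,v)=(az+\eta(a)v,\ av),
\]
where $\eta\colon\g\to\Hom(V,\fz)$ is a $1$-cocycle. Write $\theta=(\sigma,\tau)$. Then $\tau\colon\g\to V$ is a $1$-cocycle, and
\begin{equation}\label{eq:sigma}
\sigma[a,b]=a\sigma(b)-b\sigma(a)+\eta(a)\tau(b)-\eta(b)\tau(a)+\beta(\omega a,\omega b).
\end{equation}
The maps $\eta$ and $\tau$ vanish on $\h_0$, and $\sigma$ is the identity on $\fz$.

\subsection{The dilation}

If a Lie algebra $\fl$ acts by skew endomorphisms on a space $P$ with a symmetric form, define the \emph{moment} $m\colon\Lambda^2P\to\fl^*$ by $m(p,p')(l)=\langle lp,p'\rangle$. We shall realize the last three terms of \eqref{eq:sigma} as a moment for an algebra of bounded dimension.

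Let $\fk$ be the image of $\g$ in $\fo(W)$, and let $\mu$ be as in \eqref{eq:mu}. Since $\fz$ is a quotient of $\Lambda^2W$, the algebra $\g$ acts on it through $\fk$ and preserves a Euclidean product. Form the orthogonal sum
\[
U=\fz\oplus\R e,
\]
where $e$ is a unit vector killed by $\fk$. For $z\in\fz$, define $\hat z\in\fo(U)^*$ by $\hat z(A)=\langle Az,e\rangle$. The map $z\mapsto\hat z$ is injective and $\fk$-equivariant.

On $U\otimes W$ consider the symmetric form
\begin{equation}\label{eq:gram}
\langle u\otimes w,u'\otimes w'\rangle
=\frac{\langle u,u'\rangle\langle w,w'\rangle}{2\dim U}
+\varepsilon\Bigl(\langle\beta(w,w'),u\rangle\langle e,u'\rangle-\langle\beta(w,w'),u'\rangle\langle e,u\rangle\Bigr).
\end{equation}
It is invariant under the diagonal action of $\fk$. Fix $\varepsilon>0$ so small that it is positive definite. Give $V\oplus V^*$ the symmetric form for which $V$ and $V^*$ are totally isotropic and $\langle\xi,v\rangle=2\varepsilon\,\xi(v)$. Set
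\[
F=(V\oplus V^*)\oplus(U\otimes W),\qquad P=U\otimes F,\qquad \fl=\fo(U)\oplus\gl(V)\oplus\fk .
\]
The space $F$ carries the orthogonal sum of the two forms, and $P$ the tensor product form. The index of $P$ is $\dim U\cdot\dim V$, which is bounded.

The algebra $\fl$ acts on $P$ by skew endomorphisms: $\fo(U)$ acts on the first factor, $\gl(V)$ on $V\oplus V^*$, and $\fk$ on $U\otimes W$. The actions of $\g$ on $U$, $V$ and $W$ define a homomorphism $\lambda=(\lambda_1,\lambda_2,\lambda_3)\colon\g\to\fl$.

Let $(u_i)$ be an orthonormal basis of $U$, and view $\eta(a)$ as an element of $\fz\otimes V^*\subset P$. Define
\[
\phi(a)=\eta(a)+e\otimes\tau(a)+\sum_i u_i\otimes(u_i\otimes\omega a)\ \in P .
\]
Since $e$ and $\sum u_i\otimes u_i$ are invariant, $\phi$ is a $1$-cocycle for the action of $\g$ through $\lambda$.

\begin{lemma}\label{lem:moment}
The components of $m(\phi a,\phi b)$ in $\fo(U)^*$, $\gl(V)^*$ and $\fk^*$ are respectively
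\[
2\varepsilon\bigl(\eta(a)\tau(b)-\eta(b)\tau(a)+\beta(\omega a,\omega b)\bigr)^{\wedge},\qquad 0,\qquad \tfrac12\,\mu(\omega a,\omega b).
\]
\end{lemma}

\begin{proof}
Put $w=\omega a$, $w'=\omega b$ and $z=\beta(w,w')$.

Let $A\in\fo(U)$. The summand $U\otimes(V\oplus V^*)$ contributes
\[
2\varepsilon\langle A\,\eta(a)\tau(b),e\rangle+2\varepsilon\langle Ae,\eta(b)\tau(a)\rangle
\]
to $\langle A\phi a,\phi b\rangle$. Since $A$ is skew, \eqref{eq:gram} shows that the other summand contributes
\[
\sum_{i,j}\langle Au_i,u_j\rangle\langle u_i\otimes w,u_j\otimes w'\rangle
=\varepsilon\bigl(\langle Az,e\rangle-\langle Ae,z\rangle\bigr)=2\varepsilon\hat z(A).
\]
This gives the first component.

The second vanishes because $\gl(V)$ preserves the totally isotropic spaces $V$ and $V^*$, and $\fz\perp e$.

For $X\in\fk$, the third component takes the value
\[
\sum_i\langle Xu_i\otimes w,u_i\otimes w'\rangle+\sum_i\langle u_i\otimes Xw,u_i\otimes w'\rangle .
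\]
The first sum is zero because $X$ is skew on $U$ and $Xe=0$. The second equals $\frac12\langle Xw,w'\rangle$.
\end{proof}

\subsection{Absorbing the last component}

The component in $\fk^*$ does not occur in \eqref{eq:sigma}. We cancel it by modifying the bracket of $\g$, using $\kappa$.

By invariance, $\kappa(\beta(w,w'),a)=\mu(w,w')(\lambda_3a)$. So $\kappa$ defines an equivariant map $\fz\to\fk^*$ that takes $\beta(w,w')$ to $\mu(w,w')$. It is onto because $\fk$ acts faithfully on $W$. As $\fz$ is semisimple, it has an equivariant right inverse $j\colon\fk^*\to\fz$, and
\[
\kappa(j\xi,a)=\xi(\lambda_3a).
\]
Let $\g^\flat$ be the vector space $\g$ with
\[
[a,b]^\flat=[a,b]-\tfrac12\,j\mu(\omega a,\omega b),\qquad
\kappa^\flat(a,b)=\kappa(a,b)-\tfrac12\langle\omega a,\omega b\rangle .
\]
This is a Lie algebra, since we have only changed $\alpha$ by a $2$-cocycle. The form $\kappa^\flat$ is invariant, because
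\[
\kappa^\flat([a,b]^\flat,c)=\kappa([a,b],c)
-\tfrac12\bigl(\langle a\cdot\omega b,\omega c\rangle+\langle b\cdot\omega c,\omega a\rangle+\langle c\cdot\omega a,\omega b\rangle\bigr)
\]
is alternating in $a,b,c$. It is positive semidefinite on $\h$, so its index is bounded.

\subsection{End of the proof}

Let $\fl_0=\fo(U)\oplus\gl(V)$. Consider the Lie algebra $\fe=\g^\flat\times T^*\fl_0$ with the product form, and the maps
\[
\pi\colon\fe\to\fl,\quad \pi(a,l,\zeta)=(l,\lambda_3a),\qquad
\tilde\jmath\colon\fl^*\to\fe,\quad\tilde\jmath(\zeta,\xi)=(j\xi,0,\zeta).
\]
Here $l\in\fl_0$, $\zeta\in\fl_0^*$ and $\xi\in\fk^*$. The map $\pi$ is a homomorphism, and for $y\in\fe$ and $\chi\in\fl^*$ we have
\[
\pi\tilde\jmath=0,\qquad[y,\tilde\jmath\chi]=\tilde\jmath(\pi(y)\cdot\chi),\qquad\langle\tilde\jmath\chi,y\rangle=\chi(\pi y).
\]
Extend the bracket of $\fe$ to $\g'=\fe\oplus P$ by
\[
[y,p]=\pi(y)p,\qquad[p,p']=\tilde\jmath\,m(p,p').
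\]
The first two identities, with the equivariance of $m$, give the Jacobi identity. The third shows that the orthogonal sum $B$ of the forms on $\fe$ and $P$ is invariant. The index of $B$ is at most
\[
\codim\h+\dim\fl_0+\dim U\cdot\dim V,
\]
which is bounded.

Define
\[
\iota\colon\g\to\g'=\g^\flat\oplus\fl_0\oplus\fl_0^*\oplus P,\qquad
\iota(a)=\bigl(a,\ (\lambda_1a,\lambda_2a),\ (2\varepsilon\,\widehat{\sigma(a)},0),\ \phi(a)\bigr).
\]
We check that $\iota$ is a homomorphism, one component at a time. By Lemma \ref{lem:moment}, the first component of $[\iota a,\iota b]$ is
\[
[a,b]^\flat+\tfrac12\,j\mu(\omega a,\omega b)=[a,b].
\]
The second is correct because $\lambda$ is a homomorphism. The third is correct by Lemma \ref{lem:moment} and \eqref{eq:sigma}. The fourth is correct because $\phi$ is a cocycle.

Suppose that $a\in\h_0$ and $\iota(a)\in\ker B$. The maps $\lambda$, $\eta$ and $\tau$ vanish on $\h_0$. So $\phi(a)$ lies in the positive definite summand of $P$, and
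\[
0=B(\iota a,\iota a)\ge\tfrac12\langle\omega a,\omega a\rangle .
\]
Hence $a\in\fz$ and $\sigma(a)=a$. Pairing $\iota(a)$ with $\fo(U)\subset\g'$ now gives $\hat a=0$, so $a=0$.

It follows that the homomorphism
\[
\g\longrightarrow(\g'/\ker B)\times T^*(\g/\h_0)
\]
is injective. Its target is a metric Lie algebra of bounded index. This proves Theorem \ref{thm:alg}(b). \qed

\section{Proof of the geometric theorems}

\subsection{Structure and embedding}

By Proposition \ref{prop:kappa}, the Algebraic Theorem applies with $N=q(q+1)/2$. Part (b) gives Theorem \ref{thm:embedding}.

Part (a) gives assertions (i) and (ii) of Theorem \ref{thm:structure}; the bound on $\dim Z$ holds because $Z$ is a totally isotropic subspace of $\fd$. For (iii), we have
\[
\kappa([X,y],y')=\kappa(X,[y,y'])\qquad(X\in\g,\ y,y'\in\h).
\]
Thus $\mu$ factors through the bracket, and the kernel of the action of $\g$ on $W$ is $[\h,\h]^\perp$. The space $[\h,\h]$ is totally isotropic and contained in $[\fd,\fd]$. The last assertion of Proposition \ref{prop:kappa} gives $\dim\fk\le q$. \qed

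\subsection{The quadratic lower bound}

We prove Theorem \ref{thm:example}. Let $S^q$ be the round unit sphere of $\C^r=\R^{2r}$, with Levi-Civita connection $\nabla$. Each $A\in\fo(2r)$ defines a $1$-form $\vartheta_A=\langle Ax,dx\rangle$ on $S^q$. It is dual to a Killing field, so $(\nabla_v\vartheta_A)(v)=0$ for all $v$. Write
\[
\fo(2r)=\fu(r)\oplus\fv,
\]
where $\fv$ consists of the skew maps that anticommute with $i$. Then $\dim\fv=r(r-1)$. Conjugation by $e^{it}$ fixes $\fu(r)$ and acts on $\fv$ by $A\mapsto e^{2it}A$.

Since $\mathrm U(r)$ is transitive on $S^q$, we can choose $A_1,\dots,A_q\in\fu(r)$ such that the forms $\vartheta_{A_k}$ are independent at some point. Let $\Omega$ be a connected component of the open set where they are independent. It is invariant under the circle of scalars.

Give $T^*\Omega$ the Riemann extension of Patterson and Walker \cite{PW}. This is the metric for which the velocity of a curve $(x(t),\xi(t))$ has square $(\nabla_{\dot x}\xi)(\dot x)$. It has signature $(q,q)$, and its volume is a constant multiple of the Liouville volume. The circle acts on it isometrically. So does each translation $\xi\mapsto\xi+\vartheta_A$ with $A\in\fo(2r)$.

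The quotient
\[
M=T^*\Omega\big/\bigl(\mathbf Z\vartheta_{A_1}+\dots+\mathbf Z\vartheta_{A_q}\bigr)
\]
is an analytic torus bundle over $\Omega$. Its volume is a constant multiple of $\int_\Omega|\vartheta_{A_1}\wedge\dots\wedge\vartheta_{A_q}|$, which is finite. The circle and the translations by $\fv$ commute with the covering group. Hence $G=S^1\ltimes\fv$ acts isometrically and locally faithfully on $M$, where $\fv$ is regarded as an abelian group.

Let $T$ generate the Lie algebra of the circle. For any invariant form on a Lie algebra containing $\g$, and for $v,v'\in\fv$,
\[
\langle[T,v],v'\rangle=\langle T,[v,v']\rangle=0 .
\]
Since $[T,\fv]=\fv$, the space $\fv$ is totally isotropic. If the form is nondegenerate, its index is therefore at least $r(r-1)$. \qed

\begin{remark}
The whole space $\fo(q+1)$ acts on this manifold by translations, with stabilizers of dimension $q(q-1)/2$. So the bound of Lemma \ref{lem:stab} is sharp.
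\end{remark}

\end{document}
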